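# The Chow ring of a moduli space of stable objects on a K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chow motive of a smooth projective moduli space of stable objects on a twisted K3 surface is isomorphic, as an algebra, to that of a Hilbert scheme of points. The isomorphism respects Chern classes and universal families. This gives the multiplicative decomposition of the Chow ring predicted by Beauville for all these moduli spaces. In particular, it applies to every projective hyper-Kähler variety of $K3^{[n]}$-type that has a Lagrangian fibration or Picard number at least 4.

## 1. Introduction

We work over $\mathbb C$. Chow groups and motives have rational coefficients.

Beauville [Be] predicted that the Chow ring of a hyper-Kähler variety has a multiplicative grading splitting the conjectural Bloch–Beilinson filtration. Shen and Vial [SV] formulated this as the existence of a *multiplicative Chow–Künneth decomposition*. For a moduli space $M$ of stable objects on a K3 surface $S$, Shen, Yin and Zhao [SYZ] proposed that the splitting should come from the derived category. They constructed the corresponding filtration $S_\bullet\mathrm{CH}_0(M)$ on zero-cycles. We treat the whole Chow ring.

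### Previous results

- For $S^{[n]}$, a multiplicative Chow–Künneth decomposition is due to Vial [Vi1] and Neguț–Oberdieck–Yin [NOY]. Maulik–Neguț [MN] proved Beauville's *weak splitting conjecture*: the subring generated by divisors injects into cohomology. Oberdieck [O1] lifted the action of the Néron–Severi Lie algebra to the Chow ring.
- Rieß [R1] showed that birational hyper-Kähler varieties have isomorphic Chow motives, compatibly with products and Chern classes. She also proved weak splitting for varieties of $K3^{[n]}$-type with an isotropic divisor class [R2].
- For general $M$, zero-cycles are well understood [SYZ, MZ, LZ, Vi2, CLZZ]. Bülles [Bü] showed that the motive of $M$ is a summand of a sum of twisted motives of powers of $S$.
- Markman [Ma2] constructed ring isomorphisms $H^*(M)\cong H^*(S^{[n]})$ compatible with universal classes; see also [O2].
- Maulik–Shen–Yin [MSY] proved that the homological motives of $M$ and $S^{[n]}$ are isomorphic algebras. They lifted this to Chow motives for untwisted $S$ of Picard number 1, assuming the Franchetta conjecture for $S^{3n}$.

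### New results

**Theorem A.** *Let $S$ be a projective K3 surface and $\alpha\in\mathrm{Br}(S)$. Let $v$ be a primitive Mukai vector with $v^2=2n-2\ge0$, let $\sigma\in\mathrm{Stab}^\dagger(S,\alpha)$ be generic, and put $M=M_\sigma(v)$. There is an isomorphism of algebra objects in Chow motives*
$$\gamma:\mathfrak h(M)\xrightarrow{\ \sim\ }\mathfrak h(S^{[n]})$$
*whose inverse is its transpose and which preserves Chern classes. In particular, $\mathrm{CH}^*(M)\cong\mathrm{CH}^*(S^{[n]})$ as graded rings.*

An algebra isomorphism whose inverse is its transpose is called an isomorphism of *Frobenius algebras* [FV]. Theorem 2.2 gives a formula for $\gamma$ and shows that it matches the universal classes.

For a projective hyper-Kähler variety $X$ of $K3^{[n]}$-type with $n\ge2$, consider the condition
$$\mathrm{NS}(X)_{\mathbb Q}\text{ contains a class of Beauville–Bogomolov square }2-2n.\tag{$*$}$$
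It holds for the moduli spaces above, for every $X$ of Picard number at least 4, and for every $X$ with a Lagrangian fibration.

**Corollary B.** *Condition $(*)$ holds if and only if $\mathfrak h(X)\cong\mathfrak h(S^{[n]})$ as Frobenius algebras for some K3 surface $S$. In that case:*

1. *$X$ has a multiplicative Chow–Künneth decomposition, with its Chern classes in grade zero.*
2. *$X$ satisfies the weak splitting conjecture, and the action of its Néron–Severi Lie algebra lifts to $\mathfrak h(X)$.*
3. *For projective $X'$ of $K3^{[n]}$-type, the Frobenius algebras $\mathfrak h(X)$ and $\mathfrak h(X')$ are isomorphic if and only if $H^2(X,\mathbb Q)$ and $H^2(X',\mathbb Q)$ are Hodge isometric. In particular they are isomorphic if $D^b(X)\simeq D^b(X')$, as predicted by the multiplicative Orlov conjecture of Fu–Vial.*

Write $o$ for the Beauville–Voisin class of $S$, and $S_\bullet(S)$ for O'Grady's filtration [OG].

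**Corollary C.**

1. *For $\alpha=1$, the filtration of [SYZ] comes from the multiplicative grading: $S_i\mathrm{CH}_0(M)=\bigoplus_{j\le i}\mathrm{CH}_0(M)_{(2j)}$.*
2. *The product identities conjectured by Barros–Flapan–Marian–Silversmith [BFMS, Conjecture 1] hold.*
3. *The twisted Beauville–Voisin class of Chen–Li–Zhang–Zhang equals $o$, as conjectured in [CLZZ]. Hence twisted derived equivalences preserve O'Grady's filtration.*

Part 3 answers the first of the two closing questions of [SYZ]. The second has a negative answer (Proposition 8.1).

We prove nothing about varieties that fail $(*)$. The full Beauville–Voisin conjecture, on divisors together with Chern classes, is reduced for $M$ to the case of $S^{[n]}$. We do not settle that case.

### Method

We study the pushforwards to $S^l$ of products of universal classes on $M\times S^l$. We show that these cycles have three properties.

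- They do not change under wall-crossing (§4).
- In rank zero, they do not depend on the Brauer class (§5).
- For any $v$ of nonzero rank, they are determined by those of a much larger moduli space of rank zero, through a universal formula (§§6–7).

We never evaluate that formula. Instead we find an isogenous K3 surface on which the same formula computes a Hilbert scheme.

## 2. The universality theorem

### 2.1. Cycles on powers of $S$

Let $R(S)=\mathbb Q\oplus\mathrm{NS}(S)_{\mathbb Q}\oplus\mathbb Qo\subset\mathrm{CH}^*(S)$, with the Mukai pairing
$$((r,D,s),(r',D',s'))=DD'-rs'-r's.$$
Let
$$\tau=\Delta-o\times1-1\times o-\sum D_i\times D_i^*$$
be the transcendental projector, where $D_i,D_i^*$ are dual bases of $\mathrm{NS}(S)_{\mathbb Q}$.

A *monomial* on $S^l$ is an exterior product, in any order of the factors, of elements of $R(S)$ and copies of $\tau$. By [BV], $R(S)$ is a ring and $c_2(S)=24o$. Moreover, $\Delta_*D$ and $\Delta_*o$ lie in $R(S)\otimes R(S)$, and every small diagonal is a combination of monomials containing at most one $\tau$.

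A *Mukai isometry* $g:S\to S'$ is a correspondence $g=g_R+g_T$ such that:

- $g_R\in R(S)\otimes R(S')$ acts as an isometry of $R(S)$ onto $R(S')$;
- $g_T\in\tau'\circ\mathrm{CH}^2(S\times S')\circ\tau$ satisfies ${}^tg_T\circ g_T=\tau$ and $g_T\circ{}^tg_T=\tau'$.

Every isometry of $R(S)$ gives one, with $g_T=\tau$. Examples are multiplication by $e^\lambda$ for $\lambda\in\mathrm{NS}(S)_{\mathbb Q}$, and the action of the spherical twist $T_{\mathcal O}$. The action $-\Delta$ of the shift is also a Mukai isometry.

If $H^2(S,\mathbb Q)$ and $H^2(S',\mathbb Q)$ are Hodge isometric, then $\mathfrak h(S)\cong\mathfrak h(S')$ as Frobenius algebras, by Huybrechts [H3] and Fu–Vial [FV]. Such an isomorphism is a Mukai isometry.

### 2.2. Moduli spaces

Represent $\alpha$ by a $\mu_d$-gerbe $\mathscr S\to S$. Let $D(\mathscr S)$ be the bounded derived category of coherent sheaves of weight one. Since $\mathrm{CH}^*(\mathscr S)=\mathrm{CH}^*(S)$, an object $E$ has a class
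$$v^{\mathrm{CH}}(E)=\mathrm{ch}(E)(1+o)\in\mathrm{CH}^*(S).$$
Its projection to $R(S)$ is the Mukai vector $v(E)$.

If the gerbe has class $dB \bmod d$, with $B\in\frac1dH^2(S,\mathbb Z)$, the Mukai vectors form the lattice $\Lambda=R(S)\cap e^{-B}H^*(S,\mathbb Z)$ [HS]. Changing the gerbe representing $\alpha$ multiplies $v^{\mathrm{CH}}$ by $e^\lambda$, and every $\lambda\in\mathrm{NS}(S)_{\mathbb Q}$ occurs.

We use the following standard facts [Br, HMS, Yo, BM].

**(F1)** For primitive $v$ with $v^2=2n-2\ge0$, and $\sigma\in\mathrm{Stab}^\dagger$ outside a locally finite set of walls, $M_\sigma(v)$ is a projective hyper-Kähler variety of dimension $2n$.

**(F2)** If $v^2=0$, the universal family gives an equivalence with a twisted derived category of the K3 surface $M_\sigma(v)$. It sends $v$ to the point class.

**(F3)** Moduli spaces of stable twisted sheaves, for a generic polarization, occur as $M_\sigma(v)$ near the large volume limit.

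**(F4)** Suppose $x,y\in\Lambda_{\mathbb R}$ span a positive definite plane orthogonal to no $(-2)$-class. Then, for one choice of sign, $(-,x\pm iy)$ is the central charge of some $\sigma\in\mathrm{Stab}^\dagger$.

The component $\mathrm{Stab}^\dagger$ is preserved by shifts, line bundles and changes of gerbe. On the trivial gerbe it is also preserved by $T_{\mathcal O}$ [Ha, Appendix].

A universal complex $\mathcal E$ exists over a $\mu_b$-gerbe $\mathscr M\to M$. It gives a *universal class*
$$u=\mathrm{ch}(\mathcal E)(1+o)\in\mathrm{CH}^*(M\times S).$$
The other choices give exactly the classes $e^xu$ with $x\in\mathrm{CH}^1(M)$.

Write $u=\sum_{k\ge0}u_k$, where the component of *weight* $k$ satisfies
$$u_k\in\big(\mathrm{CH}^k(M)\otimes R(S)\big)\oplus\tau\,\mathrm{CH}^{k+1}(M\times S).$$
Then $u_0=v$, and Mukai isometries preserve weights. For $y\in R(S)$, pairing with $y$ gives a divisor class $(u_1,y)$ on $M$. If $(v,y)\ne0$, there is a unique universal class with $(u_1,y)=0$. We call it *$y$-normalized*. It is obtained from any $u$ by multiplying by $\exp(-(u_1,y)/(v,y))$.

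We write $\int_Y$ for pushforward along a factor $Y$. For classes $u$ on $M\times S$ and $u'$ on $M'\times S$, put
$$W(u,u')=-\int_Su^\vee u',\qquad \gamma(u,u')=c_{2n}\big(W(u,u')\big)\in\mathrm{CH}^{2n}(M\times M').$$
Here $\vee$ is $(-1)^i$ in codimension $i$, and $W$ is regarded as a Chern character. The class $W$ is the sum of the Mukai pairings $(-1)^j(u_j,u'_k)$. Hence $W(gu,gu')=W(u,u')$ for every Mukai isometry $g$. Also ${}^t\gamma(u,u')=\gamma(u',u)$.

Markman's formula [Ma1] states that, for any universal class,
$$\gamma(u,u)=\Delta_M.\tag{2.1}$$
It holds in the Chow ring, also for twisted and Bridgeland moduli spaces; see [MZ] and [Bü, §2.1].

### 2.3. Descendent integrals

Let $I(M,u)$ be the collection of all classes
$$I(M,u)_{k_1,\dots,k_l}=\int_Mu^{(1)}_{k_1}\cdots u^{(l)}_{k_l}\in\mathrm{CH}^*(S^l),$$
where superscripts indicate the factor of $S^l$.

Let $Y$ be smooth and projective. A *polynomial in $u$* is a finite sum $P(u)\in\mathrm{CH}^*(M\times Y)$ of expressions
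$$\int_{S^l}u^{(1)}_{k_1}\cdots u^{(l)}_{k_l}\cdot\Gamma,\qquad\Gamma\in\mathrm{CH}^*(S^l\times Y).$$
Polynomials are closed under products and under taking homogeneous components. By the projection formula,
$$I(M,u)=I(M',u')\quad\Longrightarrow\quad\int_MP(u)=\int_{M'}P(u').\tag{2.2}$$
In particular, an equality $I(M,u)=I(M',u')$ persists if we apply the same correspondence on $S$ to both classes, or if we $y$-normalize both.

Let $M,M'$ be moduli spaces on twisted K3 surfaces, with vectors $v,v'$. Let $g$ be a Mukai isometry with $gv=v'$. We write $M\sim_gM'$ if there are universal classes such that
$$g^{\otimes l}I(M,u)_{k_1,\dots,k_l}=I(M',u')_{k_1,\dots,k_l}\quad\text{for all }k_1,\dots,k_l.$$
This can be tested on normalized classes. So the relation is compatible with composition and inversion of Mukai isometries.

**Theorem 2.1.** *For all such $M$, $M'$ and $g$, we have $M\sim_gM'$.*

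The proof occupies §§3–7. We first deduce the precise form of Theorem A.

**Theorem 2.2.** *Let $u$ be $y$-normalized and $u'$ be $gy$-normalized. Then $\gamma=\gamma(gu,u')$ is an isomorphism of Frobenius algebras $\mathfrak h(M)\to\mathfrak h(M')$. It satisfies $(\gamma\otimes g)u=u'$ and $\gamma_*c_i(M)=c_i(M')$.*

*Proof.* Replace $u$ by $gu$. Then (2.1) still holds, and $I(M,u)=I(M',u')$ by Theorem 2.1.

Let $\Delta_M^k\subset M^k$ be the small diagonal, and let $u'_{[i]}$ be the universal class on the $i$-th factor of $M'^k$. By (2.2) and (2.1),
$$(\gamma^{\otimes k})_*\Delta^k_M=\int_M\prod_{i=1}^k\gamma(u,u'_{[i]})=\int_{M'}\prod_{i=1}^k\gamma(u',u'_{[i]})=\Delta^k_{M'}.$$
For $k=2$ this says $\gamma\circ{}^t\gamma=\Delta_{M'}$. By symmetry, ${}^t\gamma\circ\gamma=\Delta_M$. The cases $k=1$ and $k=3$ then say that $\gamma$ preserves the unit and the product.

The same argument gives $\gamma_*P(u)=P(u')$ for every polynomial $P$. Apply this to $u$ itself and to $\mathrm{ch}(T_M)=2+\Delta_M^*W(u,u)$. ∎

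The Hilbert scheme $S^{[n]}$ has Mukai vector $v_n=(1,0,1-n)$. By Witt's theorem, some isometry of $R(S)$ sends $v$ to $v_n$. So Theorem A follows from Theorem 2.2.

We will twice use a criterion in K-theory. Write $\mathbb S_\nu$ for the Schur functor of a partition $\nu$. If $|\nu|$ is sufficiently divisible, $\mathbb S_\nu\mathcal E$ descends to $M\times S$.

**Lemma 2.3.** *Let $\mathcal E,\mathcal E'$ be universal complexes for moduli spaces $M,M'$ of the same dimension, on gerbes over the same $S$. Suppose that, for some $b\ge1$ and all partitions $\nu_i$ of sizes divisible by $b$, the direct images of $\bigotimes_i\mathbb S_{\nu_i}\mathcal E^{(i)}$ and $\bigotimes_i\mathbb S_{\nu_i}\mathcal E'^{(i)}$ agree in $K_0(S^l)_{\mathbb Q}$. Then $I(M,u)=I(M',u')$.*

*Proof.* The Adams operation $\psi^j$ is a combination of Schur functors of degree $j$, and it multiplies $\mathrm{ch}_k$ by $j^k$. By Grothendieck–Riemann–Roch, the class
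$$\sum_{k_1,\dots,k_l}j_1^{k_1}\cdots j_l^{k_l}\int_M\mathrm{td}(M)\prod_i\mathrm{ch}_{k_i}(\mathcal E^{(i)})$$
is therefore the same for $M$ and $M'$ whenever $b$ divides all $j_i$. Compare coefficients of these polynomials in the $j_i$. Then take the component of codimension $\sum k_i-\dim M$, which removes the Todd class. ∎

## 3. Hilbert schemes

**Proposition 3.1.** *If $g:S\to S'$ is a Mukai isometry with $gv_n=v_n$, then $S^{[n]}\sim_gS'^{[n]}$.*

We use four known results. Let $\mathfrak q_i$ denote the Nakajima operators, which satisfy the Heisenberg relations as correspondences. Let $\mathcal Z\subset S^{[n]}\times S$ be the universal subscheme.

**(a)** The Nakajima correspondences identify $\mathfrak h(S^{[n]})$ with a direct sum of Tate twists of partially symmetrized powers of $\mathfrak h(S)$ [dCM].

**(b)** Multiplication by $\mathrm{ch}_k(\mathcal O_{\mathcal Z})$ is a linear combination of products of Nakajima operators restricted to the small diagonal, possibly multiplied by $o$. The coefficients do not depend on $S$ [MN].

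**(c)** For $n\ge2$, the Looijenga–Lunts–Verbitsky operator of each $\xi\in\mathfrak{so}(\mathrm{NS}(S^{[n]})_{\mathbb Q})=\mathfrak{so}(v_n^\perp)$ lifts to a derivation $h_\xi$ of the algebra $\mathfrak h(S^{[n]})$. Both $h_\xi$ and multiplication by a divisor are combinations of operators $\mathfrak q_i\mathfrak q_j(\Gamma)$ and $\mathfrak q_i\mathfrak q_j\mathfrak q_k(\Gamma)$, where $\Gamma$ is a monomial with at most one $\tau$ [NOY, §§1.5 and 3.1].

**(d)** The $v_n$-normalized universal class satisfies $(h_\xi\otimes1+1\otimes\xi)u=0$ in cohomology [Ma2, Theorem 3.10 and Lemma 4.13]; see also [O2, §2].

*Proof.* Call $g$ *graded* if it fixes $1$ and $o$. By (b) and the Heisenberg relations, each class $\int_{S^{[n]}}\prod_i\mathrm{ch}_{k_i}(\mathcal I_{\mathcal Z}^{(i)})$ is a universal polynomial in diagonals and copies of $o$. By [BV], it is a universal combination of exterior products of $1$, $o$ and $\Delta$. A graded $g$ preserves these three classes. This proves the proposition for graded $g$.

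Suppose $n=1$. Conjugating by $T_{\mathcal O}$ and a shift, we may use the vector $o$ and the family $\mathcal O_\Delta$. An isometry fixing $o$ is a graded one followed by some $e^\lambda$. Since the family is supported on the diagonal, $e^\lambda$ only changes the normalization.

Suppose $n\ge2$. By Witt cancellation there is a graded isometry $S\to S'$ with the same $g_T$ as $g$. We may compose it with a reflection of $\mathrm{NS}(S)_{\mathbb Q}$. It therefore remains to treat $S'=S$ and $g\in\mathrm{SO}(v_n^\perp)$. This is a connected algebraic group, so it suffices to prove invariance under its Lie algebra.

We claim that (d) holds in the Chow ring. Following the method of [Vo], we count diagonals. Let $\mathsf F_k\subset\mathrm{CH}^*(S^{[n]}\times S)$ be spanned by the Nakajima images of monomials with at most $k$ copies of $\tau$.

The cycle class map is injective on $\mathsf F_2$. Indeed, by (a) this reduces to the linear independence of $\tau_{12}\tau_{34}$, $\tau_{13}\tau_{24}$ and $\tau_{14}\tau_{23}$ in cohomology. They are independent because the transcendental lattice has rank at least 2.

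Write $u=e^x\bar u$, where $\bar u=v^{\mathrm{CH}}(\mathcal I_{\mathcal Z})$. By (b), $\bar u\in\mathsf F_1$. Since $h_\xi$ is a derivation,
$$e^{-x}(h_\xi\otimes1+1\otimes\xi)u=(h_\xi\otimes1+1\otimes\xi)\bar u+h_\xi(x)\,\bar u.$$
Contracting factors does not increase the number of copies of $\tau$, so the right side lies in $\mathsf F_2$ by (c). It vanishes by (d), which proves the claim.

Finally, $\int_{S^{[n]}}\circ\, h_\xi$ is a correspondence of codimension zero which vanishes in cohomology, so it is zero. Apply it to $\prod u_{k_i}^{(i)}$ and use the Leibniz rule and the claim. This gives $\sum_i\xi^{(i)}I(S^{[n]},u)_{k_1,\dots,k_l}=0$. ∎

## 4. Change of stability

**Proposition 4.1.** *For generic $\sigma,\sigma'\in\mathrm{Stab}^\dagger$, we have $M_\sigma(v)\sim_{\mathrm{id}}M_{\sigma'}(v)$. Moreover, the set $\{v^{\mathrm{CH}}(E):E\in M_\sigma(v)\}$ does not depend on $\sigma$.*

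We deform $S$ to a non-projective formal surface on which the wall disappears. The idea of obtaining Chow identities by specialization from such a surface is due to Huybrechts [H1].

*Proof.* **Step 1: reduction.** It suffices to compare the spaces $M_\pm$ on the two sides of a wall, near a very general point $\sigma_0$ of the wall. Their objects lie in the category $\mathcal P$ of $\sigma_0$-semistable objects of one phase. This is an abelian category of finite length. Its Mukai vectors lie in a saturated lattice $\mathcal H\subset\Lambda$ of rank two.

The isotropic vectors of $\Lambda$ are Zariski dense in a nondegenerate quadric of rank at least 3. So there is a primitive one outside $\mathcal H\cup v^\perp$. Apply the corresponding equivalence (F2). This affects neither assertion, by the remark after (2.2), which applies to arbitrary correspondences.

After a change of gerbe, we now have $v=(r,0,s)$ with $r\ne0$, and $o\notin\mathcal H$. Hence
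$$N\in\mathcal P,\quad c_1(N)=0\quad\Longrightarrow\quad v(N)\in\mathbb Zv.\tag{4.1}$$

**Step 2: deformation.** Choose a formal deformation $\hat S$ over $\mathbb C[[t]]$ whose Kodaira–Spencer class pairs nontrivially with every nonzero class of $\mathrm{NS}(S)$. The $\mu_d$-gerbe extends uniquely to $\hat{\mathscr S}$.

Below, $V=\mathbb C[[\varpi]]$ denotes a finite extension, with $t=\varpi^k$. No nontrivial line bundle lifts to $\hat S_V$, since it is obstructed modulo $\varpi^{k+1}$. Taking determinants, we see that an object of $D(\mathscr S)$ which lifts to all orders over $V$ has $c_1=0$.

Let $\mathscr M_\pm\to M_\pm$ be the $\mu_{|r|d}$-gerbe of objects $E$ with a trivialization of $(\det E)^{\otimes d}$. We lift it, together with its universal complex, one order at a time. On an affine étale chart $U$, choose a smooth lift of $U$. Then:

- The trace on $\mathrm{Ext}^2$ is an isomorphism. It sends the obstruction to lifting the complex to the obstruction to lifting its determinant [LO]. The latter vanishes, because a power of the determinant is trivial.
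- Lifts of the complex form a torsor under $\mathrm{Ext}^1=H^0(U,T_U)$. This is the group of infinitesimal automorphisms of the lift of $U$.
- The trivialization lifts, because $H^1(S,\mathcal O_S)=0$. The infinitesimal automorphisms of the complex act simply transitively on its lifts, because $r\ne0$.

So the local lifts exist and are unique up to unique isomorphism. They glue, since negative Ext groups vanish. We obtain smooth proper formal schemes $\hat M_\pm$ with twisted families $\hat{\mathcal E}_\pm$. These families are universal deformations at every point.

**Step 3: morphisms become isomorphisms.** Let $E,F$ be the complexes given by two $V$-points of $\hat M_+\sqcup\hat M_-$. A bar denotes derived reduction modulo $\varpi$. We claim:

> Every nonzero morphism $f:E\to F$ becomes an isomorphism after inverting $\varpi$.

The perfect complex $R\mathrm{Hom}(E,F)$ reduces to $R\mathrm{Hom}(\bar E,\bar F)$, which has no negative cohomology. So $\mathrm{Hom}(E,F)$ is a free $V$-module, and its reduction injects into $\mathrm{Hom}(\bar E,\bar F)$. Dividing by a power of $\varpi$, we may assume $\bar f\ne0$.

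We use Langton's modifications [La]. Let $i$ be the inclusion of the closed fibre, and put $F_0=F$, $f_0=f$. Given $f_j:E\to F_j$ with $\bar F_j\in\mathcal P$, let $N_j$ and $Q_j$ be the image and cokernel of $\bar f_j$ in $\mathcal P$. Define $F_{j+1}$ by the triangle
$$F_{j+1}\to F_j\to i_*Q_j.$$
By adjunction, $f_j$ lifts to $f_{j+1}:E\to F_{j+1}$. The triangle $Q_j[1]\to Li^*i_*Q_j\to Q_j$ gives an exact sequence
$$0\to Q_j\to\bar F_{j+1}\to N_j\to0$$
in $\mathcal P$, so the construction continues.

The map $\bar F_{j+1}\to\bar F_j$ has image $N_j$, and it maps $N_{j+1}$ onto $N_j$. All $N_j$ are nonzero quotients of $\bar E$, which has finite length. So they stabilize to an object $N\neq 0$, and the tower $(\bar F_j)$ is pro-isomorphic to $N$.

The cone of $\varpi$ commutes with homotopy limits. Hence $\operatorname{holim}F_j$ reduces to $N$ modulo $\varpi$. Its reductions modulo the powers of $\varpi$ are then perfect, and they lift $N$ to all orders. By Step 2 and (4.1), $v(N)\in\mathbb Zv$. Thus $N=\bar E$.

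For large $j$, the map $\bar f_j$ is therefore an injection in $\mathcal P$ between objects of the same class. So $f_j$ is an isomorphism. Since $F_j\to F$ is an isomorphism after inverting $\varpi$, the claim follows.

If the two points lie in the same $\hat M_\pm$, stability makes $\bar f$ itself an isomorphism. In that case the two points coincide.

**Step 4: the generic fibres agree.** Let $X_\pm$ be the rigid analytic generic fibres of $\hat M_\pm$. They are smooth and proper over $\mathbb C((t))$, and their points are the $V$-points above. Let $\Sigma\subset X_+\times X_-$ be the reduced closed subspace where $\mathrm{Hom}(E,F)\ne0$. By Step 3, this condition is equivalent to $\mathrm{Hom}(F,E)\ne0$, and both projections of $\Sigma$ are injective on geometric points.

They are also surjective. Suppose that a $V$-point $E$ of $\hat M_+$ has no partner. Let $\mathcal W$ be the relative Ext complex $R\mathrm{Hom}(E,\hat{\mathcal E}_-)[1]$ over $\hat M_{-,V}$. By Serre duality, it is a twisted vector bundle of rank $2n-2$ on the generic fibre. So $\wedge^k\mathcal W$ has $\varpi$-power torsion cohomology for $k>2n-2$.

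The derived reduction of a $\varpi$-power torsion coherent sheaf has class zero in $K_0$, because the closed fibre has trivial normal bundle. Hence $\lambda^k[\bar{\mathcal W}]=0$ for all $k$ greater than the rank $2n-2$. This forces $c_{2n}(\bar{\mathcal W})=0$. But the degree of this class depends only on $v(\bar E)=v$, and it equals 1 by (2.1) on $M_-$. This is a contradiction. The other projection is treated in the same way.

Thus $\Sigma\to X_\pm$ is finite and bijective on geometric points. Its source is reduced, its target is smooth, and the characteristic is zero. So it is an isomorphism.

On $\Sigma$, the spaces $\mathrm{Hom}(E,F)$ have constant dimension one and form a twisted line bundle $L$. Evaluation gives $\hat{\mathcal E}_+\otimes L\cong\hat{\mathcal E}_-$. Taking determinants shows that $L^{\otimes rd}$ is trivial. Therefore $\mathbb S_\nu\hat{\mathcal E}_+\cong\mathbb S_\nu\hat{\mathcal E}_-$ on the generic fibre whenever $rd$ divides $|\nu|$.

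**Step 5: specialization.** For such partitions, the higher direct images of $\bigotimes_i\mathbb S_{\nu_i}\hat{\mathcal E}_\pm^{(i)}$ are coherent sheaves on $\hat S^l$ with isomorphic generic fibres. So they are isomorphic modulo $t$-power torsion sheaves. As in Step 4, their derived reductions have the same class in $K_0(S^l)$. Base change and Lemma 2.3 give $M_+\sim_{\mathrm{id}}M_-$.

Finally, every object of $M_+$ lifts to some $E$, which has a partner $F$. The same specialization gives $[\bar E]=[\bar F]$ in $K_0(\mathscr S)$. With the symmetric statement, this proves the second assertion. ∎

From now on we write $M(v)$, or $M_{\mathscr S}(v)$, without specifying $\sigma$. Call $v$ *standard* if $M(v)\sim_gS'^{[n]}$ for some K3 surface $S'$ and some $g$. Proposition 3.1 gives:
$$v,v'\text{ standard},\quad gv=v'\quad\Longrightarrow\quad M(v)\sim_gM(v').\tag{4.2}$$
So Theorem 2.1 will follow once every $v$ is standard. By Proposition 4.1, being standard is preserved by shifts, line bundles, changes of gerbe and $T_{\mathcal O}$.

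## 5. Rank zero

**Lemma 5.1.** *Let $Y$ be a projective scheme, $\Gamma$ a constructible étale sheaf of $\mathbb Z/d$-modules on $Y$, and $\Theta$ a $\Gamma$-torsor. Let $\mathcal G$ be a coherent sheaf with an $\mathcal O_Y$-linear action of $\Gamma$, and let $\mathcal G^\Theta$ be its twist by $\Theta$. Then $[\mathcal G^\Theta]=[\mathcal G]$ in $G_0(Y)_{\mathbb Q}$.*

*Proof.* The difference $\delta(\mathcal G)=[\mathcal G^\Theta]-[\mathcal G]$ is additive in equivariant exact sequences. We use noetherian induction on $Y$. Subsheaves $\mathcal I\mathcal G$, for ideals $\mathcal I$, are invariant. So we may assume that $Y$ is integral and that $\delta$ vanishes on torsion sheaves.

Then $\delta(\mathcal G)$ depends only on the generic fibre of $\mathcal G$ with its action. Indeed, two torsion-free equivariant sheaves with the same generic fibre differ from their intersection by torsion sheaves.

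Let $f:Y'\to Y$ be the normalization in a finite extension of the function field over which the generic stalk of $\Gamma$ becomes constant. Over that field, $\mathcal G$ is a sum of characters $\chi_i$. Let $\eta$ be the inclusion of the generic point of $Y'$. Since $Y'$ is normal, $\eta_*\mu_d=\mu_d$. So each $\chi_i$ extends to a homomorphism $f^*\Gamma\to\mu_d$ on all of $Y'$.

The equivariant sheaves $\mathcal G^{\oplus\deg f}$ and $\bigoplus_if_*\mathcal O_{Y'}(\chi_i)$ have the same generic fibre. The twist of $\mathcal O_{Y'}(\chi_i)$ is a torsion line bundle, so its rational class is $[\mathcal O_{Y'}]$. Twisting commutes with $f_*$. Hence $\deg f\cdot\delta(\mathcal G)=0$. ∎

Call the gerbe $\mathscr S$ *transcendental* if its class is the reduction of an integral class orthogonal to $\mathrm{NS}(S)$. Every Brauer class has such a representative, because
$$\mathrm{Br}(S)=H^2(S,\mathbb Q)/\big(H^2(S,\mathbb Z)+\mathrm{NS}(S)_{\mathbb Q}\big).$$
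For a transcendental gerbe, the vectors of rank zero in $\Lambda$ are the $(0,D,s)$ with $D\in\mathrm{NS}(S)$ and $s\in\mathbb Z$.

**Proposition 5.2.** *Let $\mathscr S$ be transcendental, and let $w=(0,D,s)$ be primitive with $D^2\ge0$. Then $M_{\mathscr S}(w)\sim_{\mathrm{id}}M_S(w)$.*

*Proof.* If $D=0$, both spaces are $S$, with the same universal class. Otherwise, after a shift and a twist by a line bundle, we may assume that $D$ is effective and $s\ne0$. By (F3), we may take $M=M_S(w)$ and $M'=M_{\mathscr S}(w)$ to parametrize stable one-dimensional sheaves for a generic polarization $H$. Fitting support maps both spaces to $P=|D|$. We compare them as Tate–Shafarevich twists, as in [Ma3].

Let $p:\mathcal C\to P$ be the universal curve, and put $\Gamma=R^1p_*\mu_d$. The class of the gerbe has degree zero on every component of every fibre of $p$. By proper base change, the gerbe is trivial on $\mathcal C$, étale locally on $P$. The local isomorphism classes of trivializations form a $\Gamma$-torsor $\Theta$.

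A trivialization over $U\to P$ is a line bundle $L$ of weight one on the gerbe over $\mathcal C_U$, with a trivialization of $L^{\otimes d}$. Tensoring with $L$ preserves Mukai vectors of all sheaves on the fibres, and hence stability. So it gives an isomorphism $M_U\cong M'_U$.

The pair extends uniquely to the formal completion of $U\times S$ along $\mathcal C_U$. For a family $E$ supported on $\mathcal C_U$, we therefore have canonical isomorphisms
$$\mathbb S_\nu(E\otimes L)\cong\mathbb S_\nu E\qquad\text{whenever }d\text{ divides }|\nu|.\tag{5.1}$$
The same statements hold on $M$ alone when $L$ comes from a $\mu_d$-torsor on $\mathcal C_U$. They are compatible with tensor products of the bundles $L$.

We next choose universal families compatibly. Since $c_1(\psi^dE)=dD\ne0$, there are a partition $\nu_0$ of $d$ and an integer $k$ such that $\chi=\chi((\mathbb S_{\nu_0}E)(kH))$ is nonzero. Over both $M$ and $M'$, use the gerbe of sheaves $E$ with a trivialization of $\det R\Gamma((\mathbb S_{\nu_0}E)(kH))$. These are $\mu_b$-gerbes, with $b=d|\chi|$. By (5.1), tensoring with $L$ identifies them.

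When $b$ divides $|\nu|$, it also identifies the complexes $\mathbb S_\nu\mathcal E$ and $\mathbb S_\nu\mathcal E'$ on $M_U\times S\cong M'_U\times S$. This identification depends only on the isomorphism class of $L$, since automorphisms of $L$ act trivially on $L^{\otimes d}$.

For partitions of sizes divisible by $b$, let $\mathcal G^q$ and $\mathcal G'^q$ be the $q$-th direct images on $P\times S^l$ of $\bigotimes_i\mathbb S_{\nu_i}\mathcal E^{(i)}$ and $\bigotimes_i\mathbb S_{\nu_i}\mathcal E'^{(i)}$. We have shown that the pullback of $\Gamma$ acts on $\mathcal G^q$, and that $\mathcal G'^q=(\mathcal G^q)^\Theta$. Apply Lemma 5.1, push forward to $S^l$, and apply Lemma 2.3. ∎

Write $\operatorname{div}(D)$ for the largest integer dividing $D\neq0$ in $\mathrm{NS}(S)$.

**Corollary 5.3.** *On a transcendental gerbe, the vector $w=(0,D,s)$ is standard if $D\neq0$, $D^2\ge0$ and $s\equiv1\pmod{\operatorname{div}(D)}$.*

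*Proof.* Choose $\lambda$ in the dual lattice $\mathrm{NS}(S)^*$ with $\lambda\cdot D=s-1$. Since $H^2(S,\mathbb Z)$ is unimodular, $\lambda$ differs from an integral class by a rational transcendental class. So, if $d\lambda\in\mathrm{NS}(S)$, the gerbe of $d$-th roots of the line bundle $d\lambda$ is transcendental.

By Proposition 5.2, applied twice, we may work on this gerbe. It carries a line bundle of weight one and class $\lambda$. Tensoring with its inverse takes $w$ to the untwisted vector $(0,D,1)$. Then $T_{\mathcal O}$ takes this vector to $(-1,D,0)$. A shift and a twist by $\mathcal O(D)$ give $(1,0,-D^2/2)$, the vector of a Hilbert scheme. ∎

## 6. Descent from a larger moduli space

Call a pair $(v,a)$ in $\Lambda$ *admissible* if:

- $v^2\ge0$, $a^2\ge0$, and $\mathbb Zv+\mathbb Za$ is saturated of rank two;
- $(v,a)\ge6\max(v^2,a^2,2)$;
- some $A\in M(a)$ satisfies $v^{\mathrm{CH}}(A)=a$.

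By Proposition 4.1, the last condition does not depend on the stability condition.

**Proposition 6.1.** *Let $(v,a)$ and $(v',a')$ be admissible pairs on two twisted K3 surfaces. Let $g$ be a Mukai isometry with $gv=v'$ and $ga=a'$. If $M(v+a)\sim_gM(v'+a')$, then $M(v)\sim_gM(v')$.*

The proof uses a Brill–Noether locus. Related loci were used for zero-cycles in [LZ, CLZZ].

*Proof.* Put $w=v+a$, $m=(v,a)$, $c=\max(v^2,a^2,2)$ and $\mathcal H=\mathbb Zv+\mathbb Za$. The lattice $\mathcal H$ is hyperbolic.

**The wall.** Let $x=pv+qa$ satisfy $x^2\ge-2$ and $pq<0$. We claim that
$$|(x,w)|>w^2.\tag{6.1}$$
By symmetry, assume $|p|\ge|q|$. Then $2|pq|m\le3cp^2$, so $|p|\ge4|q|$. Hence
$$|(x,w)|\ge|p|m-|q|(m+c)\ge3m-c>2m+2c\ge w^2.$$

Choose a very general $\omega\in\mathcal H_{\mathbb R}^\perp$ with $\omega^2>0$. By (6.1), no $(-2)$-class is orthogonal to both $w$ and $\omega$. By (F4), there is a stability condition $\sigma_0$ with central charge $(-,w\pm i\omega)$. The classes with real central charge are exactly those in $\mathcal H$.

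By (6.1), every Jordan–Hölder factor of a $\sigma_0$-semistable object of class $v$, $a$ or $w$ has class $pv+qa$ with $p,q\ge0$. So semistable objects of class $v$ or $a$ are stable. A strictly semistable object of class $w$ has two factors, of classes $v$ and $a$.

Take $M(v)=M_{\sigma_0}(v)$, and fix $A\in M_{\sigma_0}(a)$ with $v^{\mathrm{CH}}(A)=a$. Take $M(w)$ in the adjacent chamber where $v$ has smaller phase than $a$. Its points are the $\sigma_0$-stable objects and the nonsplit extensions with subobject of class $v$ and quotient of class $a$.

**The correspondence.** Let $Y$ be the moduli space of nonsplit extensions
$$0\to E\to F\to A\to0,\qquad E\in M(v),$$
up to scalars. It has two descriptions.

First, $\mathrm{Ext}^1(A,E)$ has constant dimension $m$. So $p:Y\to M(v)$ is an étale locally trivial $\mathbb P^{m-1}$-bundle.

Second, $Y$ represents pairs consisting of $F\in M(w)$ and a nonzero map $F\to A$ up to scalars. Indeed, such a map is surjective, with kernel in $M(v)$. Let $\iota:Y\to M(w)$ be the projection.

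For $F\in M(w)$, stability gives $\mathrm{Ext}^2(F,A)=\mathrm{Hom}(A,F)^*=0$. So, for a universal family $\mathcal F$, the relative complex $R\mathrm{Hom}(\mathcal F,A)$ is a two-term complex $\mathcal V_0\to\mathcal V_1$ of twisted vector bundles. Then $Y$ is the zero scheme of $\mathcal O(-1)\to\mathcal V_1$ on the bundle $\mathbb P(\mathcal V_0)$ of lines. It has the expected dimension, because
$$\dim Y=v^2+m+1=\dim M(w)-(w,a)-1.$$

Let $U$ be the universal class of $\mathcal F$, and put $\zeta=c_1(\mathcal O(1))$. Since $v^{\mathrm{CH}}(A)=a$, we have $\mathrm{ch}(\mathcal V_1-\mathcal V_0)=W(U,a)$. The projective bundle formula gives
$$\iota_*\zeta^k=c_{(w,a)+1+k}\big(W(U,a)\big).\tag{6.2}$$

**The formula.** Let $u$ be a $y$-normalized universal class on $M(v)$. The kernel of $\mathcal F(-1)\to A$ on $Y$ is the pullback of the universal family of $M(v)$, twisted by a line bundle of degree one on the fibres of $p$. Let $\eta$ be the class of that line bundle, and put $\tilde u=e^{-\zeta}\iota^*U-a$. Then
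$$\tilde u=e^\eta p^*u,\qquad\eta=\frac{(\tilde u_1,y)}{(v,y)},\qquad p_*\eta^{m-1}=1.$$
Therefore
$$I(M(v),u)_{k_1,\dots,k_l}=\int_Y\eta^{m-1}\prod_{i=1}^l(e^{-\eta}\tilde u)^{(i)}_{k_i}.$$

Expand the right side in powers of $\zeta$ and apply (6.2). The result is the integral over $M(w)$ of a polynomial in $U$. This polynomial is built from $U$, $v$, $a$ and $y$ using only products, weight components and the Mukai pairing. All these operations commute with $g$. The same formula holds for $(v',a')$, with $gy$ in place of $y$. The proposition follows from (2.2). ∎

## 7. Proof of Theorem 2.1

**Lemma 7.1.** *Let $\mathscr S$ be transcendental. Let $v$ be primitive, with $v^2\ge0$ and rank $-r<0$. There is an admissible pair $(v,a)$ such that*
$$w=v+a=(0,D,s),\qquad D^2>0,\qquad s\equiv1\pmod{\operatorname{div}(D)}.$$

*Proof.* In this proof, a bar denotes the image in the free group $\bar\Lambda=\Lambda/\mathbb Zo$.

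Choose $a_1\in\Lambda$ of rank $r$, with $\bar a_1$ primitive and $a_1^2\ge0$. For a generic polarization $H$, there is a semistable twisted sheaf $A_1$ of class $a_1$ [Yo]. It is slope stable, since $\bar a_1$ is primitive.

The group of integral zero-cycle classes of degree zero on $S$ is divisible, and O'Grady's filtration is exhaustive [OG, Corollary 1.7]. So we can write
$$v^{\mathrm{CH}}(A_1)=a_1+[z]-j_0o$$
with $z$ an effective zero-cycle of degree $j_0$. Make elementary modifications of $A_1$ at the points of $z$, and then at points of class $o$. Twist the result by $kH$. For all $j\ge j_0$ and all $k$, this gives a slope stable sheaf $A$ with
$$v^{\mathrm{CH}}(A)=a:=e^{kH}a_1-jo.$$
Then $w=v+a=(0,D,s)$, where $D=D_0+rkH$ for a fixed $D_0$, and $s=s_k-j$ for an integer $s_k$.

Take $k$ large. Let $q$ be the divisibility of the nonzero vector $\bar v\wedge\bar w\in\wedge^2\bar\Lambda$. It does not depend on $j$, it is $O(k)$, and it is a multiple of $\operatorname{div}(D)$.

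We impose the congruence $s\equiv1\pmod{\operatorname{div}(D)}$ on $j$. For saturation, we need $v\wedge w\not\equiv0\pmod p$ for every prime $p$. This is automatic if $p\nmid q$. For $p\mid q$ there are three cases. Note that $\bar a$ is primitive.

- Suppose $p\mid\operatorname{div}(D)$. Then $w\equiv o$ and $\bar v\equiv-\bar a\not\equiv0$, so the condition holds.
- Suppose $\bar v\equiv0$. Then $v$ is a nonzero multiple of $o$ modulo $p$, so $v\wedge w=v\wedge a\not\equiv0$.
- Otherwise $p\nmid\operatorname{div}(D)$ and $v\wedge o\not\equiv0$. The condition then excludes at most one residue of $j$ modulo $p$.

By the Chinese remainder theorem, some $j\in[j_0,j_0+q)$ meets all the conditions. For this $j$, we have $a^2=a_1^2+2rj=O(k)$, whereas $(v,a)=\frac12(D^2-v^2-a^2)$ grows like $k^2$. Finally, $A$ is stable for some generic $\sigma$, by (F3) and openness of stability. So $(v,a)$ is admissible for large $k$. ∎

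*Proof of Theorem 2.1.* By (4.2), it suffices to show that every primitive $v$ with $v^2=2n-2\ge0$ is standard. We may take the gerbe to be transcendental.

Suppose first that $v$ has nonzero rank. After a shift, the rank is negative. Choose $a$ and $w=(0,D,s)$ as in Lemma 7.1. By Corollary 5.3, $w$ is standard.

By Witt's theorem, some isometry of $H^2(S,\mathbb Q)$ takes $D$ to a *primitive* integral class $D'$. Apply this isometry to the period of $S$. By surjectivity of the period map, we obtain a K3 surface $S'$ with $D'\in\mathrm{NS}(S')$. It is projective because $D'^2>0$. By §2.1, there is a Mukai isometry $S\to S'$.

On the untwisted surface $S'$, put
$$v'=-v_n,\qquad w'=\big(0,D',(v,w)\big),\qquad a'=w'-v'.$$
The pair $v',w'$ has the same Gram matrix as $v,w$. It spans a saturated lattice, because $v'$ has rank $-1$ and $D'$ is primitive. The vector $a'$ has rank one. It equals $v^{\mathrm{CH}}(I_Z(D'))$ for a subscheme $Z$ of length $a^2/2+1$ supported on a rational curve. So $(v',a')$ is admissible.

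The vector $v'$ is standard, being a shifted Hilbert scheme vector. The vector $w'$ is standard by Corollary 5.3, since $\operatorname{div}(D')=1$.

By Witt's theorem, we can modify the part $g_R$ of our Mukai isometry $g:S\to S'$ so that $gv=v'$ and $gw=w'$. By (4.2), $M(w)\sim_gM(w')$. Proposition 6.1 gives $M(v)\sim_gM(v')$. Hence $v$ is standard.

Now suppose $v=(0,D,s)$. By Proposition 5.2, we may assume that the gerbe is trivial. After twisting by a line bundle, $s\ne0$. Then $T_{\mathcal O}$ takes $v$ to a vector of nonzero rank, which is standard by the first case. ∎

This also completes the proofs of Theorems 2.2 and A.

## 8. Consequences

*Proof of Corollary B.* Markman's extension of $H^2(X,\mathbb Z)$ to a Mukai lattice has rational algebraic part $\mathrm{NS}(X)_{\mathbb Q}\oplus\langle2n-2\rangle$. Condition $(*)$ says that this form is isotropic. This holds if $\mathrm{NS}(X)$ is itself isotropic, and by Meyer's theorem it holds if the Picard number is at least 4.

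If the form is isotropic, the extended lattice is the Mukai lattice of a twisted K3 surface. By the Torelli theorem, $X$ is then birational to some $M_\sigma(v)$ [H2, §2 and the proof of Proposition 4.1]. By [R1] and Theorem A, $\mathfrak h(X)\cong\mathfrak h(S^{[n]})$ as Frobenius algebras, compatibly with Chern classes. Parts 1 and 2 now follow from [NOY], [MN] and [O1].

An isomorphism of Frobenius algebras preserves the Fujiki form. So it preserves the Beauville–Bogomolov form up to sign, and the signature forces the sign to be positive. This proves the necessity of $(*)$, and one direction of part 3.

Conversely, suppose that $H^2(X,\mathbb Q)$ and $H^2(X',\mathbb Q)$ are Hodge isometric. Then $X'$ also satisfies $(*)$. The two associated K3 surfaces have Hodge isometric rational transcendental lattices. By Witt's theorem and §2.1, a Mukai isometry matches the two Mukai vectors, and Theorem 2.2 applies. Finally, derived equivalent varieties of $K3^{[n]}$-type have Hodge isometric $H^2(-,\mathbb Q)$; see [MSY, §0.3]. ∎

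*Proof of Corollary C.* (1) Take $g$ with $g_T=\tau$ and $gv=v_n$. For $E\in M$, write $v^{\mathrm{CH}}(E)=v-\xi_E$. By [SYZ, §0.4], the classes $\xi_E$ are exactly the classes of degree zero in $S_n(S)$. These are the classes $[Z]-no$ with $Z\in S^{[n]}$.

If $\xi_E=[Z]-no$, then $g\,v^{\mathrm{CH}}(E)=v^{\mathrm{CH}}(I_Z)$. The definition of $\gamma$ and (2.1) give $\gamma_*[E]=[Z]$ in $\mathrm{CH}_0(S^{[n]})$. So $\gamma$ matches the filtrations $S_\bullet\mathrm{CH}_0$.

On $S^{[n]}$, the group $S_i\mathrm{CH}_0$ is spanned by the classes $\mathfrak q_1(x_1)\cdots\mathfrak q_1(x_i)\mathfrak q_1(o)^{n-i}1$, for points $x_1,\dots,x_i$. The zero-cycles of grade $2j$ in [NOY] are spanned by the classes $\mathfrak q_1(x_1-o)\cdots\mathfrak q_1(x_j-o)\mathfrak q_1(o)^{n-j}1$. Expanding these products proves the assertion.

(2) By §3 and Theorem 2.1, each $I(M,u)_{k_1,\dots,k_l}$ is a combination of monomials. Project it by $\tau$ on $j$ of the factors, and to $R(S)$ on the others. The result has codimension $j+\sum k_i-2n$ on those $j$ factors. A product of copies of $\tau$ has codimension $j$. So the integral vanishes unless $\sum k_i=2n$.

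By (2.1), a polynomial $P(u)$ equals $\int_M\gamma(u,u)P(u)$. It follows that
$$u^{(1)}_{k_1}\cdots u^{(l)}_{k_l}=0\ \text{ in }\mathrm{CH}^*(M\times S^l)\qquad\text{whenever }\sum k_i>2n.\tag{8.1}$$
The conjecture of [BFMS] asserts that a tautological class of codimension $c$, multiplied by $l$ homogeneous components of $(u-v)(1-o)$ on distinct factors, vanishes when $c+l>2n$. Such a tautological class is a polynomial in $u$ of total weight $c$, and each of the other factors has positive weight. So (8.1) applies.

(3) Let $o_{\mathscr S}$ be the twisted class of [CLZZ]. Take a primitive isotropic $v$ of rank $r\ne0$, and a point $E$ on a rational curve in the K3 surface $M(v)$. By [CLZZ, Theorem 1.4], $c_2(E)-r\,o_{\mathscr S}\in\mathbb Qo$.

The class $[E]$ is a multiple of a product of divisors. So the isomorphism $\gamma:\mathfrak h(M(v))\to\mathfrak h(S^{[1]})$ sends it to $o$. Since $(\gamma\otimes g)u=u'$, we get $g\,v^{\mathrm{CH}}(E)\in R(S)$. Thus $c_2(E)\in\mathbb Qo$, and $o_{\mathscr S}=o$. The last assertion now follows from [CLZZ, Theorem 1.3], which proves derived invariance of the filtration defined using $o_{\mathscr S}$. ∎

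The final question of [SYZ] asks whether $[E]\in S_i\mathrm{CH}_0(M)$ implies $c_2(E)\in S_i(S)$. As explained there, for Hilbert schemes this is equivalent to a criterion proposed by Voisin: a class $\xi$ of degree zero should lie in $S_i(S)$ if and only if $\xi^{\times(i+1)}=0$.

**Proposition 8.1.** *This criterion fails for $i=1$.*

*Proof.* Let $S$ be the smooth double plane $w^2=x^6+y^6+xz^5$. Let $f$ be the automorphism $z\mapsto\zeta z$, where $\zeta=e^{2\pi i/5}$. It multiplies the holomorphic 2-form $\omega$ by $\zeta$. For $P\in S$, put $\xi_P=(1+f_*)([P]-o)$. By [BV], $([P]-o)^{\times2}=0$. Hence $\xi_P^{\times2}=0$.

Suppose that every $\xi_P$ lies in $S_1(S)$. The pairs $(P,Q)$ with $\xi_P=[Q]-o$ form a countable union of closed subsets of $S\times S$, and one of them dominates the first factor. So there is a smooth projective surface with morphisms $p,q$ to $S$ parametrizing such pairs, with $p$ generically finite.

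Mumford's theorem gives $q^*\omega=(1+\zeta)p^*\omega$. Integrating each side against its conjugate gives $\deg q=|1+\zeta|^2\deg p$. This is impossible, because $|1+\zeta|^2$ is irrational. ∎
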